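\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\overline{\mathcal{C}}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Continuity and locality for random interlacements]{Continuity and locality of the phase transition for random interlacements on graphs of stretched-exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the vacant set of random interlacements on a unimodular transitive graph whose balls grow at least like $\exp(cr^{\alpha})$ for some $\alpha>0$. We prove that it has no infinite cluster at the critical parameter $u^{*}$. The proof gives an explicit bound on the tail of the critical cluster, which is a power law when the growth is exponential. We also show that a large ball of the graph determines $u^{*}$ up to an explicit error. The same results hold for the level sets of the Gaussian free field.
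\end{abstract}
\maketitle

\section{Introduction}

This paper addresses two questions about the critical parameter of random interlacements. Does the vacant set percolate at this parameter? And how does the parameter depend on the graph? On trees such questions can be approached by exact computation. Our main theorem answers both on a large class of transitive graphs where no such computation is available.

Random interlacements were introduced by Sznitman \cite{Szn} on $\mathbb{Z}^{d}$, $d\ge3$, and by Teixeira \cite{Tei} on general transient graphs $G=(V,\mathcal{E})$. They form a Poisson process of doubly infinite random walk trajectories, with intensity proportional to a parameter $u>0$. The vertices that no trajectory visits make up the vacant set $\mathcal{V}$, whose law $Q_{u}^{G}$ is determined by
\begin{equation}
Q_{u}^{G}[K\subset\mathcal{V}]=e^{-u\capa_{G}(K)},\qquad K\subset V\text{ finite}.\label{eq:law}
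\end{equation}
Let $\cC_{x}$ be the connected component of $x$ in $\mathcal{V}$, fix a vertex $o$, and set
\[
\theta_{G}(u)=Q_{u}^{G}[|\cC_{o}|=\infty],\qquad u_{G}^{*}=\inf\{u\ge0:\theta_{G}(u)=0\}.
\]

On a tree, $\cC_{o}$ has the law of a cluster of independent percolation \cite{Tei}. On regular trees this gives the value of $u^{*}$ and shows that $\theta(u^{*})=0$. Tassy \cite{Tas} used it to prove that on a Galton--Watson tree $u^{*}$ is deterministic and non-trivial, and to characterize it by an equation. Beyond trees, $0<u^{*}<\infty$ on nonamenable Cayley graphs \cite{Tei,TT}, and the transition on $\mathbb{Z}^{d}$ is sharp \cite{DGRST}. These results do not say what happens at $u^{*}$.

Fix $d\ge3$, $\alpha\in(0,1]$ and $c_{0}>0$. From now on $d$ denotes the degree. Let $\fG$ be the class of connected, simple, unimodular transitive graphs of degree $d$ whose balls satisfy
\begin{equation}
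|B(o,r)|\ge\exp(c_{0}r^{\alpha})\qquad\text{for all }r\ge1.\tag{A}\label{eq:A}
\end{equation}
All Cayley graphs and all amenable transitive graphs are unimodular. Every known finitely generated group that is not virtually nilpotent satisfies \eqref{eq:A} for some $\alpha$ and $c_{0}$, and Grigorchuk's gap conjecture \cite{Gri} predicts that all such groups do. Fix also an arbitrary $\beta\in(0,1)$, and for $t\ge1$ put
\[
\psi(t)=\exp(-(\log t)^{\beta})\quad\text{if }\alpha<1,\qquad\qquad\psi(t)=t^{-\delta}\quad\text{if }\alpha=1.
\]

\begin{thm}\label{thm:main}
There are $\delta>0$ and $C<\infty$, depending only on $d,\alpha,c_{0},\beta$, such that every $G\in\fG$ satisfies $1/C\le u_{G}^{*}\le C$ and
\begin{equation}
Q_{u_{G}^{*}}^{G}[|\cC_{o}|\ge n]\le C\psi(n)\qquad\text{for all }n\ge1.\label{eq:tail}
\end{equation}
In particular $\theta_{G}(u_{G}^{*})=0$, and $\theta_{G}(u_{G}^{*}-s)\le C\psi(1/s)$ for $0<s\le u_{G}^{*}\wedge1$. Moreover, if $G,G'\in\fG$ have isomorphic rooted balls of radius $R\ge1$, then
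\begin{equation}
|u_{G}^{*}-u_{G'}^{*}|\le C\psi(R).\label{eq:local}
\end{equation}
\end{thm}

The method also applies to the Gaussian free field $\varphi$ on $G$. Let $h_{G}^{*}$ be the infimum of the levels $h$ at which all components of $\{\varphi\ge h\}$ are a.s.\ finite.

\begin{thm}\label{thm:gff}
Every $G\in\fG$ satisfies $|h_{G}^{*}|\le C$. The other conclusions of Theorem \ref{thm:main} hold with $\{\varphi\ge h\}$ in place of $\mathcal{V}$ and $h^{*}$ in place of $u^{*}$.
\end{thm}

Within the class $\fG$, we know of earlier proofs of continuity for either model only on trees; see \cite{CL} for the free field. We know of no earlier locality theorem for $u^{*}$ or $h^{*}$. Our results do not cover nonunimodular graphs or graphs of polynomial growth, such as $\mathbb{Z}^{3}$, and we do not expect the rate $\psi$ to be optimal.

For Bernoulli percolation the corresponding statements were conjectured by Benjamini and Schramm, and by Schramm. Absence of critical percolation was proved for nonamenable unimodular graphs in \cite{BLPS}, for exponential growth in \cite{H16}, for some graphs of intermediate growth in \cite{HH}, and recently in general in \cite{OAI}. Locality was proved for exponential growth in \cite{H20}, together with a power law in the unimodular case, and in general in \cite{EH}. See \cite{H23} for the Ising model on nonamenable groups.

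We borrow two ideas from these works. The first is that two distinct large clusters rarely touch \cite{AKN,H20}. The second, used in \cite{OAI}, is to bring two distant large clusters together by repeatedly subdividing a path between them.

The obstacle to using these ideas is that they rest on independence. The vacant set has neither finite energy nor a BK inequality. Exploring a cluster reveals infinite trajectories, so the configuration away from the cluster is not fresh, and opening one vertex changes infinitely many others. In particular the conditional correlation inequalities on which the subdivision of \cite{OAI} is based are not available.

We therefore never modify a configuration. Instead we use a covariance identity to show that the non-monotone event that $x$ and $y$ lie in distinct clusters of size at least $n$ satisfies the Harris inequality, up to a small error, with events that concern clusters of a much smaller size $k$ (see \eqref{eq:harris}). This lets us divide the distance between the clusters by a power of $\log n$, at the price of replacing $n$ by $n^{1/16}$. Under \eqref{eq:A}, a bounded number of such steps is enough.

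Section 2 collects notation and standard facts. Section 3 shows that one trajectory does not stay long in contact with a finite cluster, which is needed to bound the error just mentioned. Section 4 contains the subdivision argument. Section 5 proves a finite-size criterion and completes the proof of Theorem \ref{thm:main}. Section 6 proves Theorem \ref{thm:gff}.

\section{Definitions and preliminary results}

Throughout, $G\in\fG$. Unless stated otherwise, the positive constants $c,C$ depend only on $d,\alpha,c_{0},\beta$. Unimodularity means that the mass transport principle
\begin{equation}
\sum_{y}F(x,y)=\sum_{y}F(y,o),\qquad x\in V,\label{eq:mtp}
\end{equation}
holds for every $F:V^{2}\to[0,\infty]$ invariant under the diagonal action of $\operatorname{Aut}(G)$.

Let $p_{t}(x,y)$ be the transition probabilities of simple random walk, and put $a=\alpha/(\alpha+2)$. By \eqref{eq:A} and the isoperimetric inequality for transitive graphs, $p_{t}(x,y)\le Ce^{-ct^{a}}$; see \cite{SC} or \cite[Section 14]{Woe}. Hence
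\begin{equation}
H(\ell):=\sum_{t\ge\ell}\sup_{x,y}p_{t}(x,y)\le Ce^{-c\ell^{a}}.\label{eq:heat}
\end{equation}
The equilibrium measure of a finite set $K$ gives to $x\in K$ the mass $e_{K}(x)$, equal to $d$ times the probability that the walk from $x$ never returns to $K$. Its total mass is $\capa(K)\le d|K|$. By \eqref{eq:heat}, $\capa(\{o\})\ge c$.

Under $\PP$, the interlacement $\omega$ is a Poisson process of intensity $u\nu$ on doubly infinite trajectories modulo time shift. The set $W_{K}$ of trajectories meeting $K$ has $\nu(W_{K})=\capa(K)$. Under $P_{x}$, let $(X_{t})_{t\ge0}$ and $(X_{-t})_{t\ge0}$ be independent simple random walks from $x$. Starting from the description of $\nu$ on $W_{\{x\}}$ in \cite[Theorem 2.1]{Tei} and reversing the excursions from $x$, we get, for $\Psi\ge0$,
\begin{equation}
\int\sum_{t\in\mathbb{Z}}1_{\{w_{t}=x\}}\Psi(w_{t+\cdot})\,\nu(dw)=d\,E_{x}[\Psi(X)].\label{eq:palm}
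\end{equation}
In particular, for finite $K$,
\begin{equation}
\nu[w\text{ visits }K\text{ at two times at least }\ell\text{ apart}]\le d|K|^{2}H(\ell).\label{eq:return}
\end{equation}

For $S\subset V$, we write $\omega+S$ for the configuration in which the vertices of $S$ are occupied as well. In this notation a trajectory is identified with its range. We set $D_{w}f(\omega)=f(\omega+w)-f(\omega)$. A function of the vacant set is \emph{local} if it depends on finitely many vertices. We will use the Mecke formula \cite[Theorem 4.1]{LP},
\[
\EE\sum_{w\in\omega}F(\omega,w)=u\int\EE[F(\omega+w,w)]\,\nu(dw).
\]

For $t\in[0,1]$, let $\omega^{t}$ be obtained by keeping each trajectory of $\omega$ with probability $t$ and adding an independent interlacement of level $(1-t)u$. Then $\omega^{t}$ has the law of $\omega$, and the law of $(\omega,\omega^{t})$ is invariant under $\operatorname{Aut}(G)$. For bounded $f$ and local $g$,
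\begin{equation}
\Cov(f,g)=u\int_{0}^{1}\!\!\int\EE[D_{w}f(\omega)\,D_{w}g(\omega^{t})]\,\nu(dw)\,dt.\label{eq:cov}
\end{equation}
Indeed, if $g$ depends on the finite set $K$, we may replace $f$ by its conditional expectation given the restriction of $\omega$ to $W_{K}$, and apply \cite[Theorem 20.2]{LP} to this finite Poisson process. The identity \eqref{eq:cov} contains the Harris inequality for local increasing functions of $\mathcal{V}$.

We set $\cC_{x}=\emptyset$ if $x$ is occupied, and
\[
M_{u}(n)=\PP[|\cC_{o}|\ge n].
\]
Let $\bC_{x}$ consist of $x$, of $\cC_{x}$, and of the neighbors of $\cC_{x}$. A trajectory $w$ is \emph{$(x,n)$-pivotal for $\omega$} if $|\cC_{x}(\omega+w)|<n\le|\cC_{x}(\omega)|$.

The \emph{exploration of $\cC_{x}$ up to size $n$} first examines $x_{1}=x$. It then examines, one at a time and following a fixed enumeration of $V$, unexamined neighbors $x_{2},x_{3},\dots$ of the vacant vertices found so far. It stops when $n$ vacant vertices have been found or there is nothing left to examine. The set $A_{x}^{n}(\omega)$ of examined vertices has at most $dn$ elements, and it equals $\bC_{x}$ if $|\cC_{x}|<n$. Step $i$ reveals the trajectories that visit $x_{i}$ and avoid $x_{1},\dots,x_{i-1}$. Given the previous steps, these form a Poisson process whose intensity is the corresponding restriction of $u\nu$.

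\begin{lem}\label{lem:basic}
Let $x\in V$ and $n\ge1$.
\begin{enumerate}
\item[(a)] Suppose that $|\cC_{x}(\omega+S)|<n$. If $|\cC_{x}(\omega)|\ge n$, or if $S$ meets $\bC_{x}(\omega+S)$, then $S$ meets $A_{x}^{n}(\omega)\cap\bC_{x}(\omega+S)$.
\item[(b)] In any configuration, for each occupied vertex $v$ there are at most $dn$ vertices $z$ with $v\in\bC_{z}$ and $|\cC_{z}|<n$.
\item[(c)] $u\int\PP[w\text{ is }(x,n)\text{-pivotal for }\omega]\,\nu(dw)\le d\sqrt{un}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $|\cC_{x}(\omega)|<n$, then $\bC_{x}(\omega+S)\subset A_{x}^{n}(\omega)$. Otherwise the $n$ vacant vertices found form a connected set that contains $x$ and is not contained in $\cC_{x}(\omega+S)$. One of them therefore lies in $\bC_{x}(\omega+S)\setminus\cC_{x}(\omega+S)$, and it must belong to $S$.

(b) Either $z=v$, or $z$ is in the cluster of one of the $d$ neighbors of $v$.

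(c) Put $Z_{K}=\omega(W_{K})-u\capa(K)$ and $A=A_{x}^{n}(\omega)\subset B(x,n)$. By the Mecke formula the left side equals $-\EE[Z_{B(x,n)};|\cC_{x}|\ge n]$. Conditioning on the exploration replaces $Z_{B(x,n)}$ by $Z_{A}$. Along the exploration $Z$ is a martingale, and $\EE[Z_{A}^{2}]=u\EE[\capa(A)]\le ud^{2}n$.
\end{proof}

\section{Contact between a trajectory and a finite cluster}

By \eqref{eq:return}, a trajectory soon leaves a given finite set for good. We need the same statement for $\bC_{x}$, which the trajectory itself helps to shape. The next lemma is the key step. It compares the continuation of a walk with a trajectory of $\omega$ passing through the current position of that walk. Put $\kappa=\lceil1+1/u\rceil$.

\begin{lem}\label{lem:tails}
Let $f$ be a local increasing function of the vacant set with values in $[0,1]$. Let $X$ be a simple random walk from a given vertex, independent of $\omega$. For all integers $s\ge1$ and $\ell\ge\kappa s^{3}$,
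\[
\EE f(\omega+X[0,\ell])-\EE f(\omega+X[0,\infty))\le C\kappa e^{-cs^{a}}.
\]
\end{lem}

\begin{proof}
Put $f_{t}=f(\omega+X[0,t])$ and $b_{t}=\EE f_{t}$. Both are non-increasing in $t$. Let $udY_{v}$ be the total number of visits of the trajectories of $\omega$ to $v$. By the Mecke formula and \eqref{eq:palm},
\begin{equation}
\EE[F(\omega)Y_{v}]=\EE[F(\omega+X')],\label{eq:bias}
\end{equation}
where $X'$ has law $P_{v}$ and is independent of $\omega$. Apply this conditionally on $X$, with $v=X_{t+s}$. The forward half of $X'$ continues $X[0,t+s]$ as a simple random walk, and the backward half can only decrease $f$. Hence
\begin{equation}
\EE[f_{t+s}Y_{X_{t+s}}]\le b_{\infty}.\label{eq:t1}
\end{equation}

Given $\omega$ and $X[0,t]$, the mean of $Y_{X_{t+s}}$ is $\sum_{v}p_{s}(X_{t},v)Y_{v}$. For fixed $x$, the variable $\sum_{v}p_{s}(x,v)Y_{v}$ has mean one. By \eqref{eq:palm}, its variance is
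\[
\frac{1}{ud^{2}}\int\Big(\sum_{j}p_{s}(x,w_{j})\Big)^{2}\nu(dw)\le\frac{2}{ud}\sum_{j\ge0}p_{2s+j}(x,x)\le\frac{H(s)}{u}.
\]
Therefore
\begin{equation}
\EE[f_{t}Y_{X_{t+s}}]\ge b_{t}-\sqrt{H(s)/u}.\label{eq:t2}
\end{equation}

The number of trajectories through $v$ is Poisson with mean at most $ud$. The number of visits of a walk to $v$ is geometric with mean at most $H(0)$. So \eqref{eq:bias} gives $\EE[Y_{v}e^{cuY_{v}}]\le Ce^{Cu}$. As $u\kappa\ge1+u$ and $\EE Y_{v}=1$, it follows that
\begin{equation}
\EE[Y_{v};Y_{v}>\kappa s]\le Ce^{-cs}.\label{eq:t3}
\end{equation}

Subtract \eqref{eq:t1} from \eqref{eq:t2}, and use \eqref{eq:t3} together with $0\le f_{t}-f_{t+s}\le1$. We obtain
\[
b_{t}-b_{\infty}\le\kappa s(b_{t}-b_{t+s})+\varepsilon,\qquad\text{where }\varepsilon=C\kappa e^{-cs^{a}}.
\]
Thus $R_{t}=b_{t}-b_{\infty}-\varepsilon$ satisfies $R_{t+s}\le(1-\frac{1}{\kappa s})R_{t}$. Starting from $R_{0}\le1$ and iterating $\kappa s^{2}$ times gives $R_{\ell}\le e^{-s}$.
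\end{proof}

\begin{prop}\label{prop:contact}
Let $x\in V$, $n,s\ge1$ and $\ell\ge\kappa s^{3}$. Let $\mathcal{L}$ be the set of pairs $(\omega,w)$ such that $|\cC_{x}(\omega+w)|<n$ and $w$ visits $\bC_{x}(\omega+w)$ at two times more than $3\ell$ apart. Then
\[
u\int\PP[(\omega,w)\in\mathcal{L}]\,\nu(dw)\le C(1+u)n^{2}e^{-cs^{a}}.
\]
\end{prop}

\begin{proof}
Call a time $t$ \emph{stable} if every neighbor $y$ of $w_{t}$ satisfies
\[
|\cC_{y}(\omega+w[t-\ell,t+\ell])|\wedge n=|\cC_{y}(\omega+w)|\wedge n.
\]
The difference between the two sides is a non-negative integer. Apply Lemma \ref{lem:tails} to functions of the form $(|\cC_{y}(\cdot+S)|\wedge n)/n$, first for the forward half and then for the backward half of the walk. This shows that under $\PP\otimes P_{o}$, time $0$ is unstable with probability at most $C\kappa ne^{-cs^{a}}$.

By \eqref{eq:palm}, the pairs in $\mathcal{L}$ for which some visit to $\bC_{x}(\omega+w)$ is unstable contribute at most
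\[
ud\sum_{v}\PP\otimes P_{v}\big[0\text{ is unstable},\ v\in\bC_{x}(\omega+X),\ |\cC_{x}(\omega+X)|<n\big].
\]
By \eqref{eq:mtp} we may fix $v=o$ and sum over $x$ instead. Lemma \ref{lem:basic}(b) then bounds this contribution by $Cu\kappa n^{2}e^{-cs^{a}}$.

Now suppose that $|\cC_{x}(\omega+w)|<n$ and that $w_{t}\in\bC_{x}(\omega+w)$ at a stable time $t$. We claim that $S=w[t-\ell,t+\ell]$ meets $A_{x}^{n}(\omega)$. This is clear if $w_{t}=x$. Otherwise $w_{t}$ has a neighbor in $\cC_{x}(\omega+w)$, so stability gives $\cC_{x}(\omega+S)=\cC_{x}(\omega+w)$, and Lemma \ref{lem:basic}(a) applies. Hence, for the remaining pairs in $\mathcal{L}$, the trajectory $w$ visits $A_{x}^{n}(\omega)$ at two times more than $\ell$ apart. This set does not depend on $w$, so \eqref{eq:return} bounds their contribution by $ud^{3}n^{2}H(\ell)$.
\end{proof}

\section{Absence of percolation at $u^{*}$}

In this section we fix $U<\infty$ and allow the constants to depend on it. We assume that
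\begin{equation}
0<u\le U\quad\text{and}\quad\theta_{G}(u)=0,\label{eq:ass}
\end{equation}
and we bound $M(n)=M_{u}(n)$ uniformly over such $u$. The central quantity is
\[
q(r,n)=\max_{\operatorname{dist}(x,y)\le r}\PP\big[\cC_{x}\ne\cC_{y},\ |\cC_{x}|\ge n,\ |\cC_{y}|\ge n\big].
\]
It is non-decreasing in $r$ and non-increasing in $n$, and $q(1,1)=0$.

Say that $w$ is \emph{$(x,N)$-splitting for $\omega$} if it is $(x,2N)$-pivotal for $\omega$ and $|\cC_{x}(\omega+w)|\ge N$. Such a trajectory is pivotal for at least $N$ vertices at once. This gives the following substitute for the two-ghost inequality of \cite{H20}.

\begin{lem}\label{lem:split}
For $x,z\in V$, $1\le k\le N$ and $t\in[0,1]$,
\[
u\int\PP\big[w\text{ is }(x,N)\text{-splitting for }\omega\text{ and }(z,k)\text{-pivotal for }\omega^{t}\big]\,\nu(dw)\le CkN^{-1/8}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}(a), such a trajectory visits both of the sets
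\begin{equation}
A_{x}^{2N}(\omega)\cap\bC_{x}(\omega+w)\qquad\text{and}\qquad A_{z}^{k}(\omega^{t})\cap\bC_{z}(\omega^{t}+w).\label{eq:two}
\end{equation}
In particular the left side is at most $u\EE[\capa(A_{z}^{k})]\le ud^{2}k$. This suffices if $u\le N^{-1/8}$. Otherwise put $s=\lceil N^{1/12}\rceil$ and $\ell=\kappa s^{3}$, so that $\ell\le CN^{3/8}$.

We discard the trajectories that visit $A_{x}^{2N}(\omega)\cup A_{z}^{k}(\omega^{t})$ at two times more than $\ell$ apart, and those that visit $\bC_{x}(\omega+w)$ at two times more than $3\ell$ apart. By \eqref{eq:return} and Proposition \ref{prop:contact}, they contribute at most $CN^{2}e^{-cs^{a}}\le CN^{-1/8}$. Let $T$ be the remaining contribution.

Define $F(v,y)=u\int\PP[\text{(i)--(iii) hold}]\,\nu(dw)$, where the conditions are:
\begin{enumerate}
\item[(i)] $w$ is $(y,2N)$-pivotal for $\omega$;
\item[(ii)] any two visits of $w$ to $\bC_{y}(\omega+w)$ are at most $3\ell$ apart in time;
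\item[(iii)] $|\cC_{v}(\omega^{t}+w)|<k$, and $w$ visits $\bC_{v}(\omega^{t}+w)$ within time $\ell$ of a visit to $\bC_{y}(\omega+w)$.
\end{enumerate}
By \eqref{eq:two}, a trajectory counted in $T$ satisfies (i)--(iii) for $v=z$ and every $y\in\cC_{x}(\omega+w)$. Hence $NT\le\sum_{y}F(z,y)$.

On the other hand, fix $y=o$. Under (ii), the visit to $\bC_{v}(\omega^{t}+w)$ required in (iii) takes place in a set of at most $5\ell+1$ times that does not depend on $v$. By Lemma \ref{lem:basic}(b), at most $(5\ell+1)dk$ vertices $v$ satisfy (iii). Now \eqref{eq:mtp} and Lemma \ref{lem:basic}(c) give
\[
NT\le\sum_{v}F(v,o)\le(5\ell+1)dk\cdot d\sqrt{2uN}\le CkN^{7/8}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:rec}
For all integers $m,r\ge1$ and $1\le k\le n$,
\begin{equation}
q(mr,n)\le m\,M(k)^{-m}\big(q(r,k)+Ckn^{-1/8}\big).\label{eq:rec}
\end{equation}
\end{prop}

\begin{proof}
Let $\operatorname{dist}(x,y)\le mr$. Choose vertices $x=z_{0},z_{1},\dots,z_{m}=y$ with consecutive distances at most $r$, and set
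\[
E=\{\cC_{x}\ne\cC_{y},\ |\cC_{x}|\ge n,\ |\cC_{y}|\ge n\},\qquad B=\bigcap_{0<i<m}\{|\cC_{z_{i}}|\ge k\}.
\]
The Harris inequality gives $\PP[B]\ge M(k)^{m}$. On $E\cap B$, two consecutive vertices $z_{i},z_{i+1}$ lie in distinct clusters of size at least $k$, so $\PP[E\cap B]\le m\,q(r,k)$. It therefore suffices to prove
\begin{equation}
\PP[E\cap B]\ge\PP[E]\,\PP[B]-Cmkn^{-1/8}.\label{eq:harris}
\end{equation}

Apply \eqref{eq:cov} with $f=1_{E}$ and $g=1_{B}$. Since $D_{w}g\le0$, the integrand is negative only when $D_{w}g(\omega^{t})=-1$ and $D_{w}f(\omega)=1$. The first condition implies that $w$ is $(z_{i},k)$-pivotal for $\omega^{t}$ for some $i$.

The second condition implies that $\cC_{x}(\omega+w)$ and $\cC_{y}(\omega+w)$ are disjoint, have size at least $n$, and lie in the same cluster of $\omega$. They are finite by \eqref{eq:ass}. The smaller one has size in $[N,2N)$ for some $N=2^{j}n$ with $j\ge0$, and the cluster of $\omega$ containing both has size at least $2N$. Thus $w$ is $(x,N)$-splitting or $(y,N)$-splitting for $\omega$. Summing Lemma \ref{lem:split} over $i$ and $j$ proves \eqref{eq:harris}.
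\end{proof}

Next we bound $q$ from below. For $n\ge2$ let $r_{n}=\lceil(4c_{0}^{-1}\log n)^{1/\alpha}\rceil$, so that $|B(o,r_{n})|\ge n^{4}$.

\begin{lem}\label{lem:lower}
For $n\ge2$, we have $\big(M(n)-M(2n)\big)M(n)\le q(r_{n},n)+C/n$.
\end{lem}

\begin{proof}
Let $f=1_{\{n\le|\cC_{o}|<2n\}}$, $g_{y}=1_{\{|\cC_{y}|\ge n\}}$ and $K=B(o,r_{n})$. When $f=1$, fewer than $2n$ vertices belong to $\cC_{o}$. So the average of $\EE[fg_{y}]$ over $y\in K$ is at most $q(r_{n},n)+2n/|K|$. It remains to bound the average of $|\Cov(f,g_{y})|$ by $C/n$.

If $D_{w}f(\omega)\ne0$, then $w$ visits $A=A_{o}^{2n}(\omega)$. If $D_{w}g_{y}(\omega^{t})\ne0$, then $|\cC_{y}(\omega^{t}+w)|<n$ and $w$ visits $A_{y}^{n}(\omega^{t})\cap\bC_{y}(\omega^{t}+w)$. By \eqref{eq:return}, outside a set of $\nu$-measure $Cn^{2}H(n)$, this visit occurs within time $n$ of the first visit to $A$. For given $w$, Lemma \ref{lem:basic}(b) shows that this is possible for at most $(2n+1)dn$ vertices $y$. As $\capa(A)\le Cn$, \eqref{eq:cov} gives
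\[
\sum_{y\in K}|\Cov(f,g_{y})|\le Cn^{3}+C|K|n^{2}H(n)\le C|K|/n.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:tail}
There are $\delta>0$ and $C<\infty$ such that \eqref{eq:ass} implies $M(n)\le C\psi(n)$ for all $n\ge1$.
\end{prop}

\begin{proof}
We claim that there are constants $\eta>0$ and $n_{0}$, with $\eta>\delta$ if $\alpha=1$, such that for $n\ge n_{0}$,
\begin{equation}
M(n)\ge\psi(n)/2\quad\Longrightarrow\quad M(n)-M(2n)\le n^{-\eta}.\label{eq:claim}
\end{equation}
Admit this for the moment. Enlarge $n_{0}$ so that $\sum_{j\ge0}(2^{j}n)^{-\eta}\le\psi(n)/2$ for $n\ge n_{0}$. If $M(n)\ge\psi(n)$ for some $n\ge n_{0}$, then induction on $j$ gives $M(2^{j}n)\ge\psi(n)/2\ge\psi(2^{j}n)/2$ for all $j$. This contradicts $\theta_{G}(u)=0$, and the proposition follows.

We now prove \eqref{eq:claim}. Suppose that $n$ is large and $M(n)\ge\psi(n)/2$. Then $M(k)\ge\psi(n)/2$ for all $k\le n$.

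\emph{The case $\alpha<1$.} Fix an integer $J$ with $(J+1)(1-\beta)/2>1/\alpha$, and put
\[
m=\lceil(\log n)^{(1-\beta)/2}\rceil,\qquad k=\lfloor n^{16^{-J}}\rfloor,\qquad q_{j}=q\big(m^{j+1},k^{16^{j}}\big),\qquad\Lambda=m\Big(\frac{2}{\psi(n)}\Big)^{m}.
\]
Then $m^{J+1}\ge r_{n}$ and $\log\Lambda\le C(\log n)^{(1+\beta)/2}$. By \eqref{eq:rec} and $q(1,1)=0$,
\[
q_{0}\le C\Lambda k^{-1/8},\qquad q_{j}\le\Lambda(q_{j-1}+C/k)\quad\text{for }1\le j\le J.
\]
Hence $q(r_{n},n)\le q_{J}\le C\Lambda^{J+1}k^{-1/8}$. Both $\Lambda$ and $1/\psi(n)$ are $n^{o(1)}$, so Lemma \ref{lem:lower} gives \eqref{eq:claim} with $\eta=16^{-J}/10$.

\emph{The case $\alpha=1$.} Since $M(1)\ge e^{-dU}$, we can take $m_{0}=\lceil c\log n\rceil$ with $c$ so small that $M(1)^{-m_{0}}\le Cn^{1/256}$. For $k=\lfloor n^{1/16}\rfloor$, \eqref{eq:rec} gives
\[
q(m_{0},k)\le Cm_{0}n^{1/256}k^{-1/8}\le n^{-1/300}.
\]
Choose a constant $m$ with $mm_{0}\ge r_{n}$ for all large $n$, and set $\delta=1/(600(m+1))$. A second use of \eqref{eq:rec}, followed by Lemma \ref{lem:lower}, gives
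\[
M(n)-M(2n)\le Cn^{\delta(m+1)}n^{-1/300}=Cn^{-1/600}.
\]
So \eqref{eq:claim} holds with $\eta=1/700>\delta$.
\end{proof}

\section{Locality of $u^{*}$}

We now show that if $M_{u}(n)$ is smaller than a suitable negative power of $\log n$, then $u^{*}$ is not much larger than $u$. As in \cite{DGRST}, we compare the interlacement with a model made of paths of finite length.

In the \emph{$L$-model} at level $v$, each nearest-neighbor path $(\gamma_{1},\dots,\gamma_{L})$ appears an independent Poisson number of times, with mean $v\lambda$, where $\lambda=d^{2-L}/L$. A vertex is vacant if it lies on no path that appears. Let $M_{v}^{L}(n)$ be the probability that the vacant cluster of $o$ has at least $n$ vertices.

Consider pairs $(w,I)$, where $w$ is a trajectory and $I$ is an interval of $L$ consecutive times along $w$. Let $\nu_{L}$ be the measure on such pairs given by $\nu$ for $w$ and by counting measure for $I$. By \eqref{eq:palm}, the $L$-model is the image of a Poisson process of intensity $(v/L)\nu_{L}$ under $(w,I)\mapsto w|_{I}$.

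\begin{lem}\label{lem:compare}
Let $n,s\ge1$, $\ell\ge\kappa s^{3}$ and $L>6\ell$. With $\Delta=C(1+u)n^{2}e^{-cs^{a}}$,
\[
M_{u/(1-6\ell/L)}^{L}(n)\le M_{u}(n)+\Delta\qquad\text{and}\qquad M_{u(1+2\ell/L)}(n)\le M_{u}^{L}(n)+\Delta.
\]
\end{lem}

\begin{proof}
We use the following observation. Suppose that a bounded number of point processes $\xi_{1},\xi_{2},\dots$ are sampled in turn, and that given the past, $\xi_{i}$ is Poisson with a finite intensity $\mu_{i}$ determined by the past. Suppose also that $\sum_{i}\mu_{i}\le\mu$ for a deterministic measure $\mu$. Then $\sum_{i}\xi_{i}$ can be completed to a Poisson process of intensity $\mu$. To see this, add a conditionally independent Poisson process of intensity $\mu-\sum_{i}\mu_{i}$. The sum has the correct Laplace functional, because $\exp\sum_{j\le i}\big(\mu_{j}(1-e^{-f})-\xi_{j}(f)\big)$ is a martingale in $i$ for every $\mu$-integrable $f\ge0$.

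For the first inequality, explore $\cC_{o}(\omega)$ up to size $n$. Let $w$ be a trajectory revealed at step $i$, and let $\tau$ be the time of its first visit to $x_{i}$. Choose $I$ uniformly among the $L-6\ell$ intervals that contain $[\tau-3\ell,\tau+3\ell]$, and record the path $w|_{I}$. The intensity of the paths recorded at step $i$ gives each path mass at most $u\lambda/(1-6\ell/L)$. It is carried by paths that visit $x_{i}$ and avoid $x_{1},\dots,x_{i-1}$, so different steps have disjoint supports. The recorded paths can thus be completed to an $L$-model at level $u/(1-6\ell/L)$.

By the Mecke formula and Proposition \ref{prop:contact}, the probability that $|\cC_{o}|<n$ and the recorded paths fail to cover $\bC_{o}\setminus\cC_{o}$ is at most $\Delta$. When they do cover this set, the cluster of $o$ in the $L$-model is contained in $\cC_{o}$. This proves the first inequality.

For the second, explore the cluster of $o$ in the $L$-model at level $u$ up to size $n$. Step $i$ reveals the pairs $(w,I)$ such that $w|_{I}$ visits $x_{i}$ and avoids $x_{1},\dots,x_{i-1}$. Record $w$ if all its visits to $\{x_{1},\dots,x_{i}\}$ are at most $2\ell$ apart in time, and discard the pair otherwise. By \eqref{eq:palm}, the expected number of discarded pairs over all steps is at most $2ud(dn)^{2}H(\ell)\le\Delta$.

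For fixed $w$, all intervals $I$ for which $(w,I)$ would be recorded meet one and the same interval of $2\ell+1$ times. There are at most $L+2\ell$ such intervals, and each is considered at one step only. So the recorded trajectories can be completed to an interlacement at level $u(1+2\ell/L)$. If nothing is discarded and the explored cluster has fewer than $n$ vertices, then it contains the cluster of $o$ for this interlacement.
\end{proof}

In the $L$-model we can use the ghost field argument of \cite{H20b}.

\begin{lem}\label{lem:osss}
If $1/n\le p\le1/24$ and $M_{v}^{L}(n)\le2p$, then
\[
-v\,\partial_{v}\log M_{v}^{L}(n^{2})\ge\frac{c}{Lp}.
\]
\end{lem}

\begin{proof}
Mark each vertex of $K=B(o,n^{2})$ independently with probability $n^{-2}$, and consider vacant clusters within $K$. Let $f$ indicate that the cluster of $o$ has at least $n^{2}$ vertices, so that $\EE f=M_{v}^{L}(n^{2})$. Let $g$ indicate that this cluster contains a mark. The cluster of any given vertex contains a mark with probability at most $M_{v}^{L}(n)+1/n\le3p$. Hence
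\begin{equation}
\Cov(f,g)\ge(1-e^{-1}-3p)\,\EE f\ge\EE f/2.\label{eq:ghost}
\end{equation}

The indicators that the paths $\gamma$ appear are independent Bernoulli variables, with parameter $\pi=1-e^{-v\lambda}\le v\lambda$. Given the marks, compute $g$ by exploring the clusters of all marked vertices, querying every path through every examined vertex. An examined vertex is marked or is adjacent to a cluster containing a mark. So each path is queried with probability at most $CLp$. The two-function OSSS inequality \cite[Section 3.3]{OSSS}, averaged over the marks, and Russo's formula give
\[
\Cov(f,g)\le\sum_{\gamma}\PP[\gamma\text{ is queried}]\,\pi(1-\pi)\,\PP[\gamma\text{ is pivotal for }f]\le-CLp\,v\,\partial_{v}\EE f.
\]
Together with \eqref{eq:ghost} this proves the lemma.
\end{proof}

\begin{prop}\label{prop:crit}
For every $u_{0}>0$ there is a constant $n_{1}$ with the following property. Let $n\ge n_{1}$, $u_{0}\le u\le n$ and $p\ge1/n$. If
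\[
M_{u}(n)\le p\qquad\text{and}\qquad\sigma:=p^{1/3}(\log n)^{1+1/a}\le1,
\]
then $u_{G}^{*}\le(1+7\sigma)u$.
\end{prop}

\begin{proof}
In this proof constants may depend on $u_{0}$. We first show that
\begin{equation}
M_{(1+\sigma)u}(n^{2})\le n^{-2}.\label{eq:step}
\end{equation}
Take $s=\lceil C(\log n)^{1/a}\rceil$ and $\ell=\lceil1+1/u_{0}\rceil s^{3}$, with $C$ so large that the error in Lemma \ref{lem:compare} is at most $n^{-2}/2$ for all sizes up to $n^{2}$ and all levels in $[u_{0},2n]$. Put $\rho=\sigma/7$, $L=\lceil12\ell/\rho\rceil$ and $v=(1+\rho)u$.

The first inequality of Lemma \ref{lem:compare} gives $M_{v}^{L}(n)\le2p$, and the same then holds at all higher levels. Integrating Lemma \ref{lem:osss},
\[
M_{(1+\rho)v}^{L}(n^{2})\le\exp\Big(-\frac{c\rho}{Lp}\Big)\le\exp\Big(-\frac{c\sigma^{3}}{\ell p}\Big)\le\exp\big(-c(\log n)^{3}\big)\le\frac{1}{2n^{2}}.
\]
Here we used $\sigma\le1$ and $\ell\le C(\log n)^{3/a}$. Since $(1+\rho)^{3}\le1+\sigma$, the second inequality of Lemma \ref{lem:compare} gives \eqref{eq:step}.

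By \eqref{eq:step}, the hypotheses hold again with $(n,u,p)$ replaced by $(n^{2},(1+\sigma)u,n^{-2})$. If $n_{1}$ is large, the new value of $\sigma$ is at most half the old one. Iterating, we get $M_{ue^{2\sigma}}(n^{2^{j}})\le n^{-2^{j}}$ for all $j\ge1$. Hence $u_{G}^{*}\le ue^{2\sigma}\le(1+7\sigma)u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $M_{u}(n)\le e^{-cu}$, Proposition \ref{prop:crit} applies with $u_{0}=1$, $p=1/n$ and $u=n$ equal to a large constant. Thus $u_{G}^{*}<U$ for a constant $U$.

Proposition \ref{prop:tail} now applies to every $u\in(u_{G}^{*},U]$. By \eqref{eq:law} and inclusion--exclusion,
\begin{equation}
M_{u}(n)=e^{-u\capa(\{o\})}-\sum_{K}\sum_{S\subset\partial K}(-1)^{|S|}e^{-u\capa(K\cup S)},\label{eq:ie}
\end{equation}
where $K$ runs over the connected sets containing $o$ with $|K|<n$, and $\partial K$ is the outer vertex boundary of $K$. So $M_{u}(n)$ is continuous in $u$, and letting $u\downarrow u_{G}^{*}$ proves \eqref{eq:tail}.

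An independent interlacement of level $s$ misses a given set of $n$ vertices with probability at least $e^{-sdn}$. Hence $M_{u_{G}^{*}-s}(n)\le Ce^{sdn}\psi(n)$ for $0\le s\le u_{G}^{*}$. Taking $n=\lceil1/s\rceil$ gives the bound on $\theta_{G}$. Taking $s=u_{G}^{*}$ and $n$ a large constant gives $u_{G}^{*}\ge c$, because $M_{0}(n)=1$.

It remains to prove \eqref{eq:local}, and we may assume that $R$ is large. Let $n=\lfloor R^{a/2}\rfloor$. Walks on $G$ and $G'$ started in $B(o,n)$ can be coupled for $R-n$ steps. Therefore
\[
|\capa_{G}(K)-\capa_{G'}(K)|\le C|K|^{2}e^{-cR^{a}}\qquad\text{for }K\subset B(o,n).
\]
The sum in \eqref{eq:ie} has at most $C^{n}$ terms. So at level $u=u_{G}^{*}$, the values of $M_{u}(n)$ on $G$ and $G'$ differ by at most $C^{n}e^{-cR^{a}}\le1/n$. By \eqref{eq:tail}, Proposition \ref{prop:crit} applies to $G'$ with $p=C\psi(n)+1/n$, and it gives
\[
u_{G'}^{*}\le u_{G}^{*}+C\psi(n)^{1/3}(\log n)^{1+1/a}.
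\]
If $\alpha<1$, we use this bound with $\beta$ replaced by $(1+\beta)/2$. If $\alpha=1$, we decrease $\delta$ in the statement. In both cases the error is at most $C\psi(R)$. Exchanging $G$ and $G'$ completes the proof.
\end{proof}

\section{Level sets of the Gaussian free field}

The field $\varphi$ is centered Gaussian with covariance $\mathsf{g}=d^{-1}\sum_{j\ge0}p_{j}$. A vertex $v$ is now \emph{open} if $\varphi_{v}\ge h$. We define $\cC_{x}$, $M_{h}(n)$ and $q(r,n)$ as before, with open vertices in place of vacant ones. For a local function $f$ of the open set, $\nabla_{v}f$ is its value with $v$ open minus its value with $v$ closed. Let $P_{z}^{k}(v)=\nabla_{v}1_{\{|\cC_{z}|\ge k\}}$. By Lemma \ref{lem:basic}(b), $\sum_{z}P_{z}^{k}(v)\le dk$.

For $0\le t<1$, put $\varphi^{t}=t\varphi+\tau\varphi'$, where $\tau=\sqrt{1-t^{2}}$ and $\varphi'$ is an independent copy of $\varphi$. Write $\langle F\rangle_{v}$ for $\EE[F\mid\varphi_{v}=h]$ times the density of $\varphi_{v}$ at $h$. Write $\langle F\rangle_{v,v'}$ for $\EE[F\mid\varphi_{v}=\varphi_{v'}^{t}=h]$ times the density of $(\varphi_{v},\varphi_{v'}^{t})$ at $(h,h)$. For local $f$ and $g$ we have $-\partial_{h}\EE f=\sum_{v}\langle\nabla_{v}f\rangle_{v}$. Gaussian interpolation, that is, differentiation of $\EE[f(\varphi)g(\varphi^{t})]$ in $t$, gives the classical analogue of \eqref{eq:cov} (see \cite{BMR}):
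\begin{equation}
\Cov(f,g)=\int_{0}^{1}\sum_{v,v'}\mathsf{g}(v,v')\big\langle\nabla_{v}f(\varphi)\,\nabla_{v'}g(\varphi^{t})\big\rangle_{v,v'}\,dt.\label{eq:gcov}
\end{equation}
Again this contains the Harris inequality. We split $\mathsf{g}=\mathsf{g}_{<}+\mathsf{g}_{>}$, where $\mathsf{g}_{<}=d^{-1}\sum_{j<\ell}p_{j}$.

\begin{lem}\label{lem:gauss}
We have $\sum_{v}\langle P_{z}^{k}(v)\rangle_{v}\le d\sqrt{k}$. Moreover, let $F\ge0$ be a local function of the open set of $\varphi$, and evaluate $P_{z}^{k}(v')$ in $\varphi^{t}$. Then
\begin{align}
\sum_{z}\sum_{v'}\mathsf{g}_{<}(v,v')\langle FP_{z}^{k}(v')\rangle_{v,v'}&\le C\tau^{-1}\ell k\,\langle F\rangle_{v},\label{eq:near}\\
\sum_{v'}\mathsf{g}_{>}(v,v')\langle FP_{z}^{k}(v')\rangle_{v,v'}&\le C\tau^{-1}H(\ell)\sqrt{k}\,\langle F\rangle_{v}\qquad\text{for each }z.\label{eq:far}
\end{align}
\end{lem}

\begin{proof}
Put $Z_{K}=\sum_{v}e_{K}(v)\varphi_{v}$. Then $\Cov(Z_{K},\varphi_{x})=1$ for $x\in K$, and $Z_{K}$ has variance $\capa(K)$. So $Z$ is a martingale along an exploration that reveals the values of $\varphi$ (compare \cite{LW}). Gaussian integration by parts gives $-\partial_{h}M_{h}(k)=\EE[Z_{B(z,k)};|\cC_{z}|\ge k]$, and the first claim follows as in Lemma \ref{lem:basic}(c).

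The same argument gives the bound $d\sqrt{k}/\tau$ for the field $b+\tau\varphi'$, for any deterministic $b$. Applying it conditionally on $\varphi$, and using $\mathsf{g}_{>}\le H(\ell)$, proves \eqref{eq:far}. For \eqref{eq:near}, use $\sum_{z}P_{z}^{k}(v')\le dk$ and $\sum_{v'}\mathsf{g}_{<}(v,v')\le\ell$, and note that the conditional density of $\varphi_{v'}^{t}$ given $\varphi$ is at most $C/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gff}]
We establish the analogues of Proposition \ref{prop:rec}, Lemma \ref{lem:lower} and Proposition \ref{prop:crit}. For the first two, suppose that all clusters at level $h$ are finite. Note that $\int_{0}^{1}\tau^{-1}dt<\infty$.

\emph{Proposition \ref{prop:rec}.} Only \eqref{eq:harris} needs a new proof. Apply \eqref{eq:gcov} to $1_{B}$ and to the indicator of the local event $E_{R}=E\cap\{|\cC_{x}|\wedge|\cC_{y}|<R\}$. A negative term arises only when opening $v$ destroys $E_{R}$. The terms with $P_{x}^{R}(v)=1$ contribute at most $\Cov(1_{\{|\cC_{x}|\ge R\}},1_{B})\le M_{h}(R)$, which tends to zero as $R\to\infty$. The same holds for $y$.

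In the other negative terms, opening $v$ joins $x$ to $y$. Let $S_{x}(v)$ indicate that $P_{x}^{2N}(v)=1$ and that $|\cC_{x}|\ge N$ when $v$ is closed. As in the proof of Proposition \ref{prop:rec}, it suffices to show that for $N\ge k$ and all $x,z$,
\[
\sum_{v,v'}\mathsf{g}(v,v')\langle S_{x}(v)P_{z}^{k}(v')\rangle_{v,v'}\le C\tau^{-1}kN^{-1/4}.
\]
Take $\ell=\lceil N^{1/4}\rceil$. By Lemma \ref{lem:gauss}, the part with $\mathsf{g}_{>}$ is at most $C\tau^{-1}H(\ell)\sqrt{kN}$. In the part with $\mathsf{g}_{<}$, bound $S_{x}(v)$ by $S(v)=N^{-1}\sum_{x'}P_{x'}^{2N}(v)$. By \eqref{eq:mtp} we may then fix $v=o$ and sum over $z$. By \eqref{eq:near}, this part is at most $C\tau^{-1}\ell k\langle S(o)\rangle_{o}$. Finally, \eqref{eq:mtp} and Lemma \ref{lem:gauss} give $\langle S(o)\rangle_{o}\le CN^{-1/2}$.

\emph{Lemma \ref{lem:lower}.} With the notation of its proof, Lemma \ref{lem:gauss} gives $\sum_{v}\langle|\nabla_{v}f|\rangle_{v}\le C\sqrt{n}$. Taking $\ell=n$ in \eqref{eq:near} and \eqref{eq:far}, we get
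\[
\sum_{y\in K}|\Cov(f,g_{y})|\le Cn^{5/2}+C|K|nH(n)\le C|K|/n.
\]
The proof of Proposition \ref{prop:tail} now applies unchanged for $h\le U$, since $M_{h}(1)\ge c(U)$.

\emph{Proposition \ref{prop:crit}.} Let $n,p,\sigma$ be as there, with $M_{h}(n)\le p$. We show that $M_{h+\sigma}(n^{2})\le n^{-2}$. Iteration then gives $h_{G}^{*}\le h+2\sigma$.

Put $\rho=\sigma/3$ and $L=\lceil C\rho^{-2}\log n\rceil$. Write $\varphi=\varphi^{L}+\chi$ as an independent sum, where $\varphi^{L}$ is the massive free field with covariance
\[
\mathsf{g}^{L}=d^{-1}\big((1+1/L)\operatorname{Id}-p_{1}\big)^{-1}=d^{-1}\sum_{j\ge0}(1+1/L)^{-j-1}p_{j}.
\]
This is possible because $\mathsf{g}-\mathsf{g}^{L}$ is positive semidefinite. By \eqref{eq:heat}, $\chi_{o}$ has variance at most $C/L$. Define $M_{h}^{L}$ using $\varphi^{L}$.

Consider either field at any level. By \eqref{eq:mtp} and Lemma \ref{lem:basic}(b), the probability that $|\cC_{o}|<n^{2}$ and that $|\chi_{v}|>\rho$ for some closed $v\in\bC_{o}$ is at most $2dn^{2}e^{-cL\rho^{2}}\le n^{-2}/2$. Consequently
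\[
M_{h+\rho}^{L}(n)\le2p\qquad\text{and}\qquad M_{h+3\rho}(n^{2})\le M_{h+2\rho}^{L}(n^{2})+n^{-2}/2.
\]

On a finite set, the inverse covariance matrix of $\varphi^{L}$ has non-positive off-diagonal entries. So the law of the open set satisfies the FKG lattice condition \cite{KR}. For such laws, if $f,g$ are $\{0,1\}$-valued, $f$ is increasing and $g$ is computed by a decision tree, then
\[
\Cov(f,g)\le\sum_{v}\PP[v\text{ is queried}]\,\Cov(f,1_{\{v\text{ open}\}});
\]
this is the OSSS inequality of \cite{DRT} in the two-function form of \cite{H20b}. Apply it at levels above $h+\rho$, with $f$, $g$ and the exploration from Lemma \ref{lem:osss}. Each vertex is queried with probability at most $Cp$. The rows of $\mathsf{g}^{L}$ sum to $L/d$, so \eqref{eq:gcov} for $\varphi^{L}$ and the density bound $C/\tau$ give $\sum_{v}\Cov(f,1_{\{v\text{ open}\}})\le-CL\,\partial_{h}\EE f$. With \eqref{eq:ghost}, this yields
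\[
M_{h+2\rho}^{L}(n^{2})\le\exp\Big(-\frac{c\rho}{Lp}\Big)\le\exp\Big(-\frac{c\sigma^{3}}{p\log n}\Big)\le\frac{1}{2n^{2}}.
\]

\emph{Conclusion.} Since $M_{h}(n)\le\PP[\varphi_{o}\ge h]$, the criterion just proved gives $h_{G}^{*}\le C$. By Lemma \ref{lem:gauss}, $M_{h}(n)$ is $d\sqrt{n}$-Lipschitz in $h$. This gives the analogue of \eqref{eq:tail} and, with $n=\lceil1/s\rceil$, the bound on the percolation probability at level $h_{G}^{*}-s$. The inequality $M_{h}(n)\ge1-n\PP[\varphi_{o}<h]$ then gives $h_{G}^{*}\ge-C$.

For locality, let $n=\lfloor R^{a/2}\rfloor$. The covariance matrices of the two fields on $B(o,n)$ have all eigenvalues at least $1/(2d)$, and their entries differ by at most $Ce^{-cR^{a}}$. The two laws on $B(o,n)$ are therefore within $C^{n}e^{-cR^{a}}\le1/n$ in total variation when $R$ is large. The proof ends as for \eqref{eq:local}.
\end{proof}

\end{document}
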